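\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{dfi}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\def\R{\mathbb{R}}
\def\Ch{\mathsf{C}}
\def\Si{\mathsf{S}}
\def\A{\mathcal{A}}
\def\vol{\mathrm{vol}\,}
\def\Ric{\mathrm{Ric}}
\def\Hess{\mathrm{Hess}\,}
\def\sd{\mathrm{sd}}

\title{$L^{q,p}$-cohomology without bounded geometry: discretization,
quasi-isometry invariance and spectral gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Pansu identified the $L^{q,p}$-cohomology of a uniformly acyclic manifold
of bounded geometry with its packing cohomology. We prove this theorem
without bi-Lipschitz charts, assuming only volume bounds and a condition on
the real homology of small balls. All his exponents are covered, products
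are preserved, and the isomorphism is topological in the limiting cases
too. The result applies in every degree to noncollapsed manifolds with
sectional curvature bounded below. In degrees $\le2$, for a range of
exponents containing $p=q=2$, a lower Ricci bound suffices. The conjectures
of Lott and of Honda--Mondino on the first positive eigenvalue of the Hodge
Laplacian follow.
\end{abstract}

\tableofcontents

\section{Introduction}

$L^{q,p}$-cohomology measures the failure of closed $L^p$ forms to have
primitives in $L^q$. Its role in large scale geometry rests on its
quasi-isometry invariance, \cite{Gr}, \cite{El}, \cite{Du}. The most
complete statement is Theorem 1 of Pansu's paper \cite{P}, which includes
limiting exponents and cup-products. It requires \emph{bounded geometry}:
balls of a fixed radius must lie in uniformly bi-Lipschitz Euclidean
charts. Later variants, \cite{Seq}, \cite{GoP}, \cite{PT}, also assume
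bounded geometry. Ends of unbounded geometry are allowed in \cite{Sp}, for
$L^2$-cohomology and a special class of homotopy equivalences.

Charts serve to import Poincar\'e inequalities from $\R^n$. We derive such
inequalities from topology instead, and improve Pansu's theorem
\begin{itemize}
\item by replacing charts with conditions on the volume and the homology of
small balls,
\item by obtaining topological isomorphisms for all exponents,
\item by requiring only a lower Ricci bound and noncollapsing in low
degrees.
\end{itemize}

There are three ingredients.
\begin{enumerate}
\item Poincar\'e duality lets us thicken simplices, at every small scale,
into currents of controlled density.
\item The inequalities of Bourgain--Brezis and Lanzani--Stein follow from a
monotonicity formula which makes sense in metric spaces.
\item Under a Ricci bound, a weighted Bochner formula gives an exponential
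gain at most scales, while topology causes only a polynomial loss.
\end{enumerate}

Manifolds are smooth, complete, connected, without boundary, of dimension
$n\ge2$. Coefficients are real. The space $H^{q,p,k}(X)$ consists of closed
$L^p$ forms of degree $k$, modulo those having a primitive in $L^q$. Its
\emph{exact} part $EH^{q,p,k}(X)$ is the kernel of the map to $H^k(X,\R)$.
Packing cohomology $\ell^{q,p}H^k(X)$ is recalled in subsection \ref{pack}.
All these spaces carry quotient topologies, which need not be Hausdorff.

\begin{dfi}
A Riemannian $n$-manifold $X$ has \emph{controlled geometry} if there are
$\Lambda\ge2$ and $r_*>0$ such that, for all $x\in X$ and $0<r\le r_*$,
\begin{itemize}
\item[(V)] $\Lambda^{-1}r^n\le\vol B(x,r)\le\Lambda r^n$;
\item[(H)] $B(x,r)$ is orientable, and the inclusion
$B(x,r/\Lambda)\subset B(x,r)$ induces zero in reduced homology.
\end{itemize}
\end{dfi}

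\begin{dfi}[\cite{P}]
$X$ has \emph{uniformly vanishing cohomology up to degree $k-1$} if to each
$R$ there corresponds an $R'$ such that all inclusions
$B(x,R)\subset B(x,R')$ induce zero in reduced cohomology (equivalently,
homology) in degrees $\le k-1$.
\end{dfi}

\begin{thm}\label{main}
Let $1\le k\le n$, $1\le p\le q\le\infty$ and
$\frac1p-\frac1q\le\frac1n$. Let $X$ be a Riemannian $n$-manifold with
\begin{enumerate}
\item controlled geometry,
\item uniformly vanishing cohomology up to degree $k-1$.
\end{enumerate}
As in \cite{P}, two triples $(p,q,k)$ are exceptional. For
$(1,\frac n{n-1},n)$, the space $L^1$ is replaced with the local Hardy
space $h^1$. For $(n,\infty,1)$, the space $L^\infty$ is replaced with
$bmo$.

Then the Whitney map is an isomorphism of topological vector spaces
\[
\ell^{q,p}H^k(X)\longrightarrow EH^{q,p,k}(X).
\]
Among non-exceptional triples, it takes cup-products to wedge products.
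These spaces, their topologies and these products are quasi-isometry
invariants of manifolds satisfying 1 and 2.
\end{thm}

In degrees $1\le i<k$ we have $H^i(X,\R)=0$, so the theorem, applied with
$i$ in place of $k$, computes all of $H^{q,p,i}(X)$.

Bounded geometry implies controlled geometry. The converse fails: take the
connected sum of $\R^3$ with widely spaced, smaller and smaller copies of
$\R P^3$. More importantly, by an argument of Grove and Petersen, the
conditions $\sec\ge-1$ and $\inf_x\vol B(x,1)>0$ imply controlled geometry
(Proposition \ref{sec}).

Condition (H) cannot be dropped. Attach widely spaced unit spheres to
hyperbolic $3$-space along thinner and thinner necks. This preserves (V),
uniform vanishing and the quasi-isometry type. But $d$ no longer has closed
range on $L^2$ functions, so $EH^{2,2,1}$ becomes nonzero.

A lower Ricci bound does not imply (H), as rescaled Eguchi--Hanson metrics
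show. It is nevertheless enough in low degrees.

\begin{thm}\label{ricci}
Let $k\le2$. Assume that $p>2$, or that $p=2$ and
$\frac1p-\frac1q<\frac1n$. Then Theorem \ref{main} remains true when
controlled geometry is replaced with the conditions $\Ric\ge-(n-1)$ and
$\inf_x\vol B(x,1)>0$.
\end{thm}

We do not know whether this restriction on $p$ is needed when $k=2$. Our
estimates are uniform, so they have content for closed manifolds as well.

\begin{cor}\label{gap}
Given $n,D,v$, there is $c>0$ with the following property. Let $X$ be a
closed Riemannian $n$-manifold of diameter $\le D$ and volume $\ge v$.
\begin{enumerate}
\item If $\sec\ge-1$, every positive eigenvalue of the Hodge Laplacian, in
every degree, is at least $c$.
\item If $\Ric\ge-(n-1)$, every positive eigenvalue of the Hodge Laplacian
on $1$-forms is at least $c$.
\end{enumerate}
\end{cor}

Statement 1 was conjectured by Lott \cite[p.~918]{Lo}, see also
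\cite[Conjecture 6.2]{AT}. Statement 2 was conjectured by Honda and Mondino
\cite{HM}, who proved it for $n\le4$ under a two-sided Ricci bound. Other
earlier bounds of this type assume two-sided sectional curvature bounds,
\cite{CoC}, \cite{Ma}, or a lower bound on the injectivity radius,
\cite{BMT}.

The closest antecedent of our method is Semmes' Poincar\'e inequality for
\emph{functions} on Ahlfors regular, linearly locally contractible
manifolds, \cite{Sem}, see also \cite{BMW}. The idea of producing an
integral kernel from topology at all scales is his. Proposition
\ref{homotopy} can be viewed as an extension of his theorem to forms of all
degrees.

\subsection{Plan of the paper}

Section \ref{input} estimates sums of operators acting at dyadic scales.
Section \ref{cochains} sets up cochains and Whitney forms. Section
\ref{thick} constructs thick simplices and deduces a homotopy formula, to
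which these estimates apply. Section \ref{qi} proves Theorem \ref{main}.
Section \ref{curv} deals with curvature bounds and proves Theorem
\ref{ricci} and Corollary \ref{gap}.

\section{Analytical input}\label{input}

From now on $X$ satisfies (V), and we rescale so that $r_*=1$. The letters
$C,c$ denote positive constants which depend only on $n$, $\Lambda$, the
exponents, and parameters fixed in the statement at hand.

\subsection{Elementary forms and blocks}

An \emph{elementary $m$-form} on a ball $B$ of radius $\rho$ is a form
$f_0\,df_1\wedge\dots\wedge df_m$ with $f_i\in C_c^\infty(B)$, $|f_i|\le1$
and $|df_i|\le1/\rho$. An \emph{$i$-current} will mean an integrable field
$\xi$ of $i$-vectors. We write $\langle\omega,\xi\rangle=\int\omega(\xi)$
and $\langle\omega,\partial\xi\rangle=\langle d\omega,\xi\rangle$.

A parameter $\nu$ lets us treat both theorems at once: $\nu=1$ for Theorem
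\ref{main}, in which case unit balls are orientable, and $\nu=2$ for
Theorem \ref{ricci}. Exponents $(p,q)$ are \emph{admissible} if they are
allowed in the corresponding theorem.

\begin{dfi}
A \emph{block} of degree $i$, with constant $C$, on a ball $B$ of radius
$\rho\le1$ is
\begin{itemize}
\item if $\nu=1$, a sum of at most $C$ currents
$\omega\mapsto\int_B\omega\wedge\alpha$, where $\alpha$ is an elementary
$(n-i)$-form on $B$;
\item if $\nu=2$, an $i$-current $\xi$, compactly supported in $B$, with
$\|\xi\|_2\le C\rho^{i-n/2}$.
\end{itemize}
\end{dfi}
A block on $B$ is also a block on a larger ball of comparable radius
$\le1$, with a larger constant. For both values of $\nu$,
\begin{equation}\label{block}
|\langle\omega,\xi\rangle|\le
C\rho^i\Big(\rho^{-n}\int_B|\omega|^\nu\Big)^{1/\nu}.
\end{equation}

\subsection{A monotonicity formula}

The Euclidean limiting inequalities are due to \cite{BB}, \cite{LS},
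\cite{VS}, and their versions on balls to \cite{BFP}. The next two lemmas
replace them. The second is inspired by Stolyarov's use of heat flow
monotonicity to measure how far a measure is from a Dirac mass, \cite{St}.

For a finite positive measure $\mu$ on $X$, put
\[
\beta(x,\rho)=\inf_{z\in X}\int_{B(x,\rho)}\frac{d(y,z)}\rho\,d\mu(y),
\qquad G(x)=\int_0^1\rho^{1-n}\beta(x,\rho)\frac{d\rho}\rho .
\]
Note that $\rho\beta(x,\rho)$ is monotone under inclusion of balls.

\begin{lem}\label{cancel}
Let $m\ge1$, let $T$ be an $m$-current with $\partial T=0$ in
$B=B(x,\rho)$, and let $\mu=|T|\,\mathrm{vol}$ on $B$. Every elementary
$m$-form $\alpha$ on $B$ satisfies
$|\langle\alpha,T\rangle|\le C\rho^{-m}\beta(x,\rho)$.
\end{lem}

\begin{proof}
The form $df_1\wedge\dots\wedge df_m$ has a primitive compactly supported
in $B$, so $T$ vanishes on it. We may therefore replace $f_0$ with
$f_0-f_0(z)$, for any $z$. Finally $|f_0(y)-f_0(z)|\le d(y,z)/\rho$.
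\end{proof}

\begin{lem}\label{mono}
For every finite positive measure, $\|G\|_{n/(n-1)}\le C\mu(X)$.
\end{lem}

\begin{proof}
Normalize $\mu(X)=1$ and fix $1<s<\frac n{n-1}$. Put
$m(y,\rho)=\int e^{-d(y,z)/\rho}d\mu(z)$. Then $0<m\le1$ and
\[
\rho\,\partial_\rho m(y,\rho)
=\int\frac{d(y,z)}\rho\,e^{-d(y,z)/\rho}d\mu(z)\ge0 .
\]
For $y\in B=B(x,\rho)$, the weights $e^{-d(x,\cdot)/\rho}$ and
$e^{-d(y,\cdot)/\rho}$ agree up to a factor $e$. We bound the infimum
defining $\beta$ in two ways: by taking $z=x$, and by averaging over $z$
with the probability measure $m(x,\rho)^{-1}e^{-d(x,z)/\rho}d\mu(z)$. This
gives
\[
\beta(x,\rho)\le\mu(B)\le e\,m(x,\rho),\qquad
\beta(x,\rho)\le\frac e{m(x,\rho)}
\int_B\rho\,\partial_\rho m(y,\rho)\,d\mu(y).
\]
Multiplying the second bound by the power $s-1$ of the first,
\[
\beta(x,\rho)^s\le C\int_B\rho\,\partial_\rho(m^{s-1})(y,\rho)\,d\mu(y).
\]
Let $F(x)=\int_0^1\rho^{-n}\beta(x,\rho)^s\,d\rho/\rho$. Fubini's theorem
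and (V) yield
\[
\int_XF\le C\int_X\int_0^1\partial_\rho(m^{s-1})\,d\rho\,d\mu\le C .
\]
Split the integral defining $G$ at $\rho=t$. Use H\"older's inequality
below $t$, noting that $1-n+n/s>0$, and use $\beta\le1$ above $t$. Then
$G\le C(t^{1-n+n/s}F^{1/s}+t^{1-n})$ for every $t>0$. The choice
$t=F^{-1/n}$ gives $G^{n/(n-1)}\le CF$.
\end{proof}

\subsection{The $bmo$ and $h^1$ norms}

The $bmo$ norm of a function $f$ is the supremum of its mean oscillations
on balls of radius $\le1$, plus the supremum of the averages of $|f|$ on
unit balls. An \emph{atom} is an $n$-form supported in a ball of radius
$r\le1$, bounded by $r^{-n}$, and of integral zero unless $r=1$. The $h^1$
norm of $\omega$ is the infimum of $\sum|\lambda_i|$ over all
decompositions $\omega=\sum\lambda_ia_i$ into atoms. For exceptional
triples, these norms are understood in place of $\|\cdot\|_q$ and
$\|\cdot\|_p$ respectively.

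\subsection{Summing over scales}

\begin{pro}\label{sum}
Let $\rho_j=2^{-j}\rho_0$, $j\ge0$, with $\rho_0\le1/10$. For each $j$, let
\[
K_j\omega=\sum_a\langle\omega,\xi_a\rangle\,\alpha_a ,
\]
where $\xi_a$ is a block of degree $k$ and $\alpha_a$ is an elementary
$(k-1)$-form, both on a ball $B_a$ of radius $\rho_j$. Assume that the
constants of the blocks, and the multiplicity of the family $(B_a)$, are
bounded independently of $j$.

Then $K=\sum K_j$ converges and is continuous on $L^\nu_{loc}$. If $(p,q)$
is admissible and $\omega$ is a closed $L^p$ form of degree $k$, there is a
form $\psi$ such that
\[
d\psi=dK\omega,\qquad\|\psi\|_q\le C\|\omega\|_p .
\]
One can take $\psi=K\omega$ unless $(p,q)=(n,\infty)$ and $k\ge2$.
\end{pro}

\begin{proof}
By \eqref{block},
$|K_j\omega(x)|\le
C\rho_j(\rho_j^{-n}\int_{B(x,2\rho_j)}|\omega|^\nu)^{1/\nu}$.
This gives the first assertion. It also gives, for $\nu\le p\le q$,
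\begin{equation}\label{young}
\|K_j\omega\|_q\le C\rho_j^{1-n(1/p-1/q)}\|\omega\|_p ,
\end{equation}
first for $q=p$ and $q=\infty$, then in between by H\"older's inequality.
Moreover $|K_j\omega|\le C\rho_jM\omega$, where
\[
M\omega(x)=\sup_{\rho\le1/5}
\Big(\rho^{-n}\int_{B(x,\rho)}|\omega|^\nu\Big)^{1/\nu}.
\]
By (V) and Vitali's lemma, $M$ is bounded on $L^p$ for $p>\nu$.

If $\frac1p-\frac1q<\frac1n$, sum \eqref{young} over $j$. There remain five
cases with $\frac1p-\frac1q=\frac1n$.

\smallskip
1. \emph{$\nu<p<n$.} Following Hedberg \cite{He},
\[
|K\omega|\le C\sum_j\min(\rho_jM\omega,\ \rho_j^{1-n/p}\|\omega\|_p)
\le C(M\omega)^{p/q}\|\omega\|_p^{1-p/q}.
\]
Take $L^q$ norms.

\smallskip
2. \emph{$p=1$, $k<n$.} Here $\nu=1$. On an oriented ball, $\omega$ defines
a current without boundary, of degree $n-k\ge1$. Let
$\mu=|\omega|\,\mathrm{vol}$. By Lemma \ref{cancel},
$|\langle\omega,\xi_a\rangle|\le C\rho_j^{k-n}\beta(x,2\rho_j)$ for all
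$x\in B_a$. Hence
\[
|K\omega(x)|\le C\sum_j\rho_j^{1-n}\beta(x,2\rho_j)\le CG(x),
\]
and Lemma \ref{mono} applies.

\smallskip
3. \emph{$p=n$, $k\ge2$.} Here $n>\nu$. We argue by duality, as in
\cite{BB}. Let $T$ be the boundary of a smooth compactly supported
$k$-current, and $\mu=|T|\,\mathrm{vol}$. For all $x\in B_a$,
\[
|\langle\omega,\xi_a\rangle|\le C\rho_j^kM\omega(x),\qquad
|\langle\alpha_a,T\rangle|\le C\rho_j^{1-k}\beta(x,2\rho_j).
\]
Average the product over $B_a$, then sum over $a$ and $j$:
\[
|\langle K\omega,T\rangle|\le C\int_XM\omega\cdot G
\le C\|\omega\|_n\|T\|_1 .
\]
By the Hahn--Banach theorem, some $\psi$ with
$\|\psi\|_\infty\le C\|\omega\|_n$ agrees with $K\omega$ on all such $T$.
This means that $d\psi=dK\omega$.

\smallskip
4. \emph{$p=n$, $k=1$.} We have
$|K_j\omega|+\rho_j|dK_j\omega|\le C\|\omega\|_n$. On a ball of radius
$r\le1$, the terms with $\rho_j>r$ therefore have total oscillation
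$\le C\|\omega\|_n$. By \eqref{young}, the other terms have total $L^n$
norm $\le Cr\|\omega\|_n$, hence average size $\le C\|\omega\|_n$ on the
ball. When $r=1$ all terms are of the second kind. This bounds
$\|K\omega\|_{bmo}$.

\smallskip
5. \emph{$p=1$, $k=n$.} It suffices to treat an atom $\omega$ of radius
$r$. If $\rho_j\le r$, then
$\|K_j\omega\|_q\le C\rho_j\|\omega\|_q\le C\rho_j/r$. If $\rho_j>r$,
boundedly many $B_a$ meet the support of $\omega$. Each $\xi_a$ is given by
a $C/\rho_j$-Lipschitz function, so
$|\langle\omega,\xi_a\rangle|\le Cr/\rho_j$. Since $\|\alpha_a\|_q\le C$,
we get $\|K_j\omega\|_q\le Cr/\rho_j$. Sum over $j$.
\end{proof}

\section{Cochains and Whitney forms}\label{cochains}

Put $r_j=2^{-j}$, $j\ge5$. Choose a maximal $r_j$-separated set
$Y_j\subset X$ and a nearest point map $\pi_j:X\to Y_j$. By (V), the number
of points of $Y_j$ in a ball of radius $R\le1/2$ is bounded in terms of
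$R/r_j$. Chaining along geodesics extends this to all $R$. Choose a smooth
partition of unity $(\chi^j_y)_{y\in Y_j}$, with $\chi_y^j$ compactly
supported in $B(y,2r_j)$ and $|d\chi^j_y|\le C/r_j$.

\subsection{Packing cohomology}\label{pack}

Let $\Ch_i$ be the vector space with basis the tuples
$\sigma=(\sigma_0,\dots,\sigma_i)\in X^{i+1}$. It has the usual boundary
$\partial$ and an $\ell^1$ norm $|\cdot|_1$. Tuples of diameter $\le t$
span a subcomplex $\Ch(t)$. A \emph{cochain of size $t$} is a linear form
on $\Ch_i(t)$, and $\delta\kappa=\kappa\circ\partial$. A cochain is
\emph{supported in $B$} if it vanishes on tuples not contained in $B$.

For a cochain $\kappa$ defined on all of $\Ch_k$, the packing norms are
\[
\|\kappa\|_{p,S}=\sup_{(B_a)}
\Big\|\Big(\sup_{B_a^{k+1}}|\kappa|\Big)_a\Big\|_{\ell^p},
\]
where $(B_a)$ runs over families of disjoint balls of radius $S$.

\begin{dfi}
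$\A^{p,k}$ is the Fr\'echet space of $k$-cochains such that
$\|\kappa\|_{p,S}<\infty$ for all $S$. The space $\ell^{q,p}H^k(X)$
consists of the cocycles of $\A^{p,k}$, modulo those which belong to
$\delta\A^{q,k-1}$.
\end{dfi}

Thus all sizes are used simultaneously, as in \cite{El}. Individual sizes
are discussed in Remark \ref{sizes}. For fixed $j$, the family
$(B(y,S))_{y\in Y_j}$ splits into boundedly many disjoint families. Using
it in place of the $(B_a)$ therefore gives an equivalent system of
seminorms. Note that $\A^{p,k}\subset\A^{q,k}$ when $p\le q$.

\subsection{Chain maps and linear algebra}

Let $\Si$ be the smooth singular chain complex of $X$, and $\Si(t)$ the
span of simplices of diameter $\le t$. Taking vertices defines a chain map
$V:\Si\to\Ch$. All chain maps below preserve the augmentation, and only
degrees $\le n+1$ are considered. A linear map has \emph{reach} $\le u$ if
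the image of each simplex lies within distance $u$ of its first vertex.

\begin{lem}\label{carrier}
Let $t\le u$. Let $f,g$ be chain maps of reach $\le u$, defined on $\Ch(t)$
or $\Si(t)$ up to some degree.
\begin{enumerate}
\item If they take values in $\Ch$, then $f-g=\partial h+h\partial$ up to
that degree, where $h$ has reach $\le Cu$. A bound on all $|f\sigma|_1$ and
$|g\sigma|_1$ gives a bound on all $|h\sigma|_1$.
\item Assume (H) and $u\le c$. If $f,g$ take values in $\Si$, they are
again related by a homotopy of reach $\le Cu$. Moreover there is a chain
map $A:\Ch(t)\to\Si$ of reach $\le Ct$ with $Ax=x$. In degrees $\le1$, $A$
exists without (H).
\end{enumerate}
\end{lem}

\begin{proof}
This is the method of acyclic carriers. By induction on the degree,
$f\sigma-g\sigma-h\partial\sigma$ is a reduced cycle within distance $Cu$
of $\sigma_0$. In case 1, let $h\sigma$ be its cone with apex $\sigma_0$.
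In case 2, fill it using (H). Likewise, let $A\sigma$ fill
$A\partial\sigma$. In degree 1, a minimizing geodesic does this.
\end{proof}

The fillings in case 2 come with no bound on their mass. Bounds will be
recovered afterwards from the following fact.

\begin{lem}\label{linear}
Let $\mathsf M$ be an integer matrix whose dimensions and entries are
bounded by $N$. If $\mathsf Ma=b$ has a real solution, it has one with
$|a|\le C(N)|b|$. The kernel of $\mathsf M$ is spanned by integer vectors
of norm $\le C(N)$.
\end{lem}

\begin{proof}
There are finitely many such matrices.
\end{proof}

\subsection{The Whitney map and multiplicative structure}

Following Whitney \cite{Wh}, consider the $i$-form with values in $\Ch_i$
\[
w^j_i=\sum_{y_0,\dots,y_i\in Y_j}
\chi^j_{y_0}\,d\chi^j_{y_1}\wedge\dots\wedge d\chi^j_{y_i}
\ (y_0,\dots,y_i).
\]
From $\sum_y\chi^j_y=1$ we get $dw_i^j=\partial w^j_{i+1}$. Hence
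$W_j\kappa:=\kappa(w^j_i)$, which is defined for cochains of size $4r_j$,
satisfies $dW_j=W_j\delta$. For the same reason,
$\sigma\mapsto\int_\sigma w^j$ is a chain map $\Si\to\Ch$.

The cup-product is
$(\kappa\smile\kappa')(\sigma)=\kappa(\sigma_0,\dots,\sigma_k)\,
\kappa'(\sigma_k,\dots,\sigma_{k+k'})$.

\begin{lem}\label{whitney}
\begin{enumerate}
\item On cochains of size $4r_j$, we have $W_{j+1}-W_j=dQ_j+Q_j\delta$,
with $Q_j\kappa=\sum_\tau\kappa(\tau)q_\tau$. Here $\tau$ runs over tuples
in $Y_j\cup Y_{j+1}$ of diameter $\le4r_j$, and $q_\tau$ is a sum of at
most $C$ elementary forms on $B(\tau_0,6r_j)$.
\item If $\kappa,\kappa'$ are cocycles, then
$W_j\kappa\wedge W_j\kappa'-W_j(\kappa\smile\kappa')$ has a primitive
bounded at each $x$ by $C(j)\sup|\kappa|\sup|\kappa'|$. The suprema are
over tuples in $B(x,2r_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathsf E$ be a chain complex with augmentation $\epsilon$. Let
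$u_i,u_i'$ be $i$-forms with values in $\mathsf E_i$, such that
$du_i=\partial u_{i+1}$, $du'_i=\partial u'_{i+1}$ and
$\epsilon u_0=\epsilon u'_0=1$. Suppose that a linear map $\Gamma$,
depending smoothly on $x\in X$, satisfies $\partial\Gamma z=z$ on reduced
cycles. Put
\[
h_0=0,\qquad h_{i+1}=\Gamma(u_i-u'_i-dh_i).
\]
We claim that $u_i-u'_i=dh_i+\partial h_{i+1}$. This is clear for $i=0$.
For $i\ge1$, the argument of $\Gamma$ has boundary
$d(u_{i-1}-u'_{i-1}-\partial h_i)=ddh_{i-1}=0$ by induction, and the claim
follows.

For 1, take $\mathsf E=\Ch$, $u=w^{j+1}$, $u'=w^j$, and for $\Gamma$ the
map $\Gamma_0\sigma=\sum_y\chi_y^j\,(y,\sigma)$. Set
$Q_j\kappa=\kappa(h_i)$. The coefficient of $\tau$ in $h_i$ is a universal
linear combination of products with one factor for each vertex $y$ of
$\tau$. That factor is $\chi^j_y$, $\chi_y^{j+1}$ or the differential of
one of them. So $q_\tau$ is as stated.

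For 2, take $\mathsf E=\Ch\otimes\Ch$ and
$u_i=\sum_{a+b=i}w^j_a\otimes w^j_b$, coefficients being multiplied by the
wedge product. Let $u'$ be the image of $w^j$ under the Alexander--Whitney
diagonal, and let
$\Gamma=\Gamma_0\otimes1+(w_0^j\epsilon)\otimes\Gamma_0$. The cochain
$\kappa\otimes\kappa'$ vanishes on boundaries, so
$(\kappa\otimes\kappa')(h_{k+k'})$ is the required primitive. At $x$, the
chain $h_{k+k'}$ involves only the boundedly many points of
$Y_j\cap B(x,2r_j)$. Its coefficients are polynomials in the $\chi^j_y$ and
$d\chi^j_y$, of bounded degree and with bounded coefficients.
\end{proof}

Suppose that $\frac1{p''}=\frac1p+\frac1{p'}\le1$ and
$\frac1{q''}=\frac1p+\frac1{q'}=\frac1{p'}+\frac1q$, where $p\le q$. As in
\cite{P}, H\"older's inequality shows that the product of a $(q,p)$-class
and a $(q',p')$-class is a well defined $(q'',p'')$-class, for forms and
for cochains. The primitive in Lemma \ref{whitney}(2) then belongs to
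$L^{p''}\cap L^\infty\subset L^{q''}$. Thus $W_j$ is multiplicative in
cohomology. By Lemma \ref{whitney}(1), the map it induces does not depend
on $j$. We call it the \emph{Whitney map}.

\section{Thick simplices}\label{thick}

\subsection{Functions and 1-forms}

We begin with the idea in degree 1. Replace each point $x$ with a density
$\theta_jx$ of integral 1, spread at scale $r_j$. Suppose that
$\theta_{j+1}x-\theta_jx$ is the boundary of a vector field of size
$Cr_j^{1-n}$, supported in $B(x,Cr_j)$. A telescoping sum then bounds
$f(x)-\langle f,\theta_jx\rangle$ by a Riesz potential of $|df|$. In higher
degrees, all small tuples must be thickened in a compatible way.

\begin{dfi}\label{defthick}
$X$ has \emph{thick simplices up to degree $k$} if for every $S\ge4$ there
are $C$, $j_0$ and, for all $j\ge j_0$, linear maps $\theta_j,\eta_j$ as
follows.
\begin{enumerate}
\item For each tuple $\sigma\in\Ch_i(Sr_j)$, $i\le k$, the current
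$\theta_j\sigma$ is a block of degree $i$ on $B(\sigma_0,Cr_j)$, with
constant $C$.
\item For each tuple $\sigma\in\Ch_i(Sr_{j+1})$, $i\le k-1$, the current
$\eta_j\sigma$ is such a block, of degree $i+1$.
\item $\langle1,\theta_jx\rangle=1$, $\ \partial\theta_j=\theta_j\partial$,
and $\theta_{j+1}-\theta_j=\partial\eta_j+\eta_j\partial$.
\end{enumerate}
\end{dfi}

\begin{pro}\label{exist}
A manifold with controlled geometry has thick simplices up to degree $n$,
with $\nu=1$. The constants $C$ and $j_0$ depend only on $n,\Lambda,S$.
\end{pro}

The thickening of an $i$-simplex will be the Whitney form of an
$(n-i)$-cochain. Each scale is built directly from the topology of $X$,
rather than from the next scale. This is why constants do not accumulate.

\subsection{Filling compactly supported cocycles}

In this subsection $X$ is oriented and has controlled geometry. Let
$\kappa$ be an $n$-cocycle of size $u$, supported in a ball. Let $[X]$ be
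the locally finite fundamental cycle of a smooth triangulation of mesh
$\le cu$, and let $r_j\le cu$. Lemma \ref{carrier}(1), applied to $V$ and
$\sigma\mapsto\int_\sigma w^j$, shows that
\[
\kappa(V[X])=\int_XW_j\kappa .
\]
So this number depends neither on the triangulation nor on $j$. We denote
it by $\int\kappa$. It is an integer if $\kappa$ has integer values.

\begin{lem}\label{fill}
Let $x\in X$ and $\rho\le c$.
\begin{enumerate}
\item There is an $n$-cocycle $\kappa$ of size $c\rho$, supported in
$B(x,\rho)$, with $\int\kappa=1$ and $\sup|\kappa|\le C$.
\item Let $0<\varepsilon\le1$ and $1\le m\le n$. Let $\kappa$ be a bounded
$m$-cocycle of size $\varepsilon\rho$, supported in $B(x,\rho)$. If $m=n$,
assume that $\int\kappa=0$. Then $\kappa=\delta\lambda$ at size
$c\varepsilon\rho$, where $\lambda$ is supported in $B(x,4\Lambda\rho)$ and
$\sup|\lambda|\le C(\varepsilon)\sup|\kappa|$.
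\end{enumerate}
\end{lem}

\begin{proof}
In case 1, put $\varepsilon=1$. Choose $t=r_j$ between
$c'\varepsilon\rho$ and $2c'\varepsilon\rho$. The constant
$c'(n,\Lambda)$ is taken so small that all reaches below, which are at most
$Ct$, are less than $\varepsilon\rho/100$. Write $Y,\pi,W,w$ for the
objects at scale $r_j$. Let $A:\Ch(3t)\to\Si$ be given by Lemma
\ref{carrier}. Note that $\pi$ maps $\Ch(t)$ into $\Ch(3t)$.

1. Let $Z$ be the space of $n$-cocycles of size $3t$ on $Y$ which are
supported in $B(x,2\rho/3)$. Consider the linear form
$z\mapsto\int z\circ\pi$ on $Z$. It is not zero. Indeed, let $\gamma$ be a
smooth $n$-form of integral 1, supported in $B(x,\rho/2)$. Then
$z(\sigma)=\int_{A\sigma}\gamma$ defines an element of $Z$. By Lemma
\ref{carrier}(2), $A\pi V[X]-[X]$ is the boundary of a locally finite
chain, so $\int z\circ\pi=1$.

By Lemma \ref{linear}, $Z$ is spanned by integer valued cocycles bounded by
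$C$. On one of them, say $z'$, our linear form takes a nonzero value, which
is an integer. Divide $z'\circ\pi$ by this integer.

2. The form $W\kappa$ is closed and compactly supported in $B(x,2\rho)$.
Its integral vanishes if $m=n$. Poincar\'e duality
$H^m_c(U)\simeq H_{n-m}(U)$ is natural under inclusions of open sets. Hence
(H) gives $W\kappa=d\phi$, with $\phi$ smooth and compactly supported in
$B(x,2\Lambda\rho)$.

The chain map $f\sigma=\int_{A\sigma}w$ on $\Ch(3t)$ has reach $\le Ct$.
Write $f-1=\partial h+h\partial$ as in Lemma \ref{carrier}(1). Since
$\kappa(f\sigma)=\int_{A\partial\sigma}\phi$, the cochain
\[
\lambda_1(\tau)=\int_{A\tau}\phi-\kappa(h\tau)
\]
satisfies $\delta\lambda_1=\kappa$ at size $3t$. It is supported in
$B(x,3\Lambda\rho)$.

Now consider the equation $\delta\lambda_2=\kappa_{|Y}$, where the unknown
is a cochain of size $3t$ on $Y$, supported in $B(x,3\Lambda\rho)$. It is a
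linear system with bounded integer coefficients, whose dimensions are
bounded in terms of $\varepsilon$. We have just shown that it is solvable.
By Lemma \ref{linear}, it has a solution with
$\sup|\lambda_2|\le C(\varepsilon)\sup|\kappa|$.

Finally, $1-\pi=\partial h'+h'\partial$ on $\Ch(t)$, where $h'$ has reach
$\le Ct$ and $|h'\tau|_1\le C$. Take
$\lambda=\lambda_2\circ\pi+\kappa\circ h'$.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Proposition \ref{exist}]
Assume first that $X$ is oriented, and let $j$ be large. We attach to each
tuple $\sigma\in\Ch_i(Sr_j)$, $i\le n$, an $(n-i)$-cochain
$\Theta_j\sigma$, in such a way that
\[
\textstyle\int\Theta_jx=1,\qquad\delta\Theta_j=\Theta_j\partial .
\]
For $i=0$, use Lemma \ref{fill}(1) with $\rho=r_j$. For $i\ge1$, the
cochain $\Theta_j\partial\sigma$ is a cocycle by induction, of integral
zero if $i=1$. Let $\Theta_j\sigma$ be the primitive given by Lemma
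\ref{fill}(2), with $\rho$ a bounded multiple of $r_j$.

Next, for $\sigma\in\Ch_i(Sr_{j+1})$, $i\le n-1$, define inductively an
$(n-i-1)$-cochain $H_j\sigma$ by solving
\[
\delta H_j\sigma=\Theta_{j+1}\sigma-\Theta_j\sigma-H_j\partial\sigma .
\]
The right-hand side is a cocycle, of integral zero if $i=0$, so Lemma
\ref{fill}(2) applies again.

Each induction has at most $n+1$ steps. So there are $\varepsilon$ and $C$,
depending only on $n,\Lambda,S$, such that all $\Theta_j\sigma$ and
$H_j\sigma$ are bounded by $C$, are supported in $B(\sigma_0,Cr_j)$, and
satisfy the above identities at size $\varepsilon r_j$.

To a compactly supported $(n-i)$-form $\alpha$, associate the current
$[\alpha]:\omega\mapsto(-1)^{i(i+1)/2}\int\omega\wedge\alpha$. By Stokes'
formula, $\partial[\alpha]=[d\alpha]$. Fix $N$ with
$2^{-N}\le c\varepsilon$, and put
\[
\theta_j\sigma=[W_{j+N}\Theta_j\sigma],\qquad
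\eta_j\sigma=[W_{j+N+1}H_j\sigma+Q_{j+N}\Theta_j\sigma].
\]
Each of these involves boundedly many elementary forms, with bounded
coefficients, so it is a block. The first two identities of Definition
\ref{defthick} are clear. By Lemma \ref{whitney}(1),
\[
\partial\eta_j+\eta_j\partial
=[W_{j+N+1}(\Theta_{j+1}-\Theta_j)+(W_{j+N+1}-W_{j+N})\Theta_j]
=\theta_{j+1}-\theta_j .
\]

If $X$ is not orientable, carry out the construction on its orientation
cover. Unit balls of $X$ are orientable and hence lift, so the cover has
controlled geometry. A tuple of diameter $<1/3$ has exactly two lifts of
the same diameter, and lifting is compatible with faces. Push forward the
currents attached to the two lifts, and take their average.
\end{proof}

\subsection{A homotopy formula}

Assume that $X$ has thick simplices up to degree $k$, with $\nu=1$ or $2$.
Fix $S$. We are free to increase $j_0$, and do so until all balls below
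have radius $\le1/10$. For $L^\nu_{loc}$ forms of degree $\le k$, put
\[
I_j\omega(\sigma)=\langle\omega,\theta_j\sigma\rangle,\qquad
J_j\omega(\sigma)=\langle\omega,\eta_j\sigma\rangle,\qquad P_j=W_jI_j .
\]

\begin{pro}\label{homotopy}
Let $(p,q)$ be admissible. For every exact $L^p$ form $\omega$ of degree
$k$ there is a form $\psi$ such that
\[
\omega=P_{j_0}\omega+d\psi,\qquad\|\psi\|_q\le C\|\omega\|_p .
\]
\end{pro}

\begin{proof}
On smooth forms of degree $\le k-1$, Definition \ref{defthick} gives
$I_jd=\delta I_j$ and $I_{j+1}-I_j=\delta J_j+J_jd$. Together with Lemma
\ref{whitney}(1), this yields
\[
P_{j+1}-P_j=dK_j+K_jd,\qquad K_j=W_{j+1}J_j+Q_jI_j .
\]
In each degree $\le k$, the operators $K_j$, $j\ge j_0$, have the form
required in Proposition \ref{sum}, with radii a fixed multiple of $r_j$.
Let $K$ be their sum. For smooth $\phi$ of degree $\le k-1$, the forms
$P_j\phi$ converge in the sense of distributions to
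\[
P_\infty\phi:=P_{j_0}\phi+dK\phi+Kd\phi .
\]

We claim that $P_\infty$ is the identity. Clearly $P_\infty1=1$, and
$P_\infty$ commutes with $d$. By \eqref{block},
$|P_j\phi(x)|\le C\sup_{B(x,Cr_j)}|\phi|$. Apply this to $(f-f(x))\phi$,
where $f$ is a smooth function. We find that $P_j(f\phi)-fP_j\phi$ tends to
zero locally uniformly, so $P_\infty(f\phi)=fP_\infty\phi$. By induction on
the degree, $P_\infty$ fixes all forms $f_0\,df_1\wedge\dots\wedge df_i$,
$i\le k-1$. Since it commutes with cut-off functions, the claim follows.

By approximation, $\phi=P_{j_0}\phi+dK\phi+Kd\phi$ holds whenever $\phi$
and $d\phi$ belong to $L^\nu_{loc}$. The complex of such forms computes de
Rham cohomology, so $\omega=d\phi$ for one of them. Differentiating gives
$\omega=P_{j_0}\omega+dK\omega$. Now apply Proposition \ref{sum}.
\end{proof}

\begin{cor}\label{sobolev}
Assume in addition that $X$ is closed, of diameter $\le D$. Then every
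exact $k$-form $\omega$ has a primitive with
$\|\phi\|_q\le C\|\omega\|_p$. Here $C$ depends only on $n,\Lambda,p,q,D$
and the constants of Definition \ref{defthick} for $S=4$.
\end{cor}

\begin{proof}
The cardinality of $Y_{j_0}$ is bounded. On this set, the cochain
$I_{j_0}\omega$ of size $4r_{j_0}$ is a coboundary, and it is bounded by
$C\|\omega\|_p$. By Lemma \ref{linear}, it equals $\delta\lambda$ with
$\sup|\lambda|\le C\|\omega\|_p$. Take $\phi=W_{j_0}\lambda+\psi$.
\end{proof}

\section{Quasi-isometry invariance}\label{qi}

\subsection{Changing size}

\begin{lem}\label{rips}
There is $C_1\ge1$ with the following property. Let $0\le i\le n-1$, and
assume (H) if $i\ge2$. Let $r_j\le u\le c$. Suppose that
$B(x,R+C_1u)\subset B(x,R')$ induces zero on $\tilde H_i$. Let
$z\in\Ch_i(u)$ be a reduced cycle with vertices in $Y_j\cap B(x,R)$.

Then $z=\partial b$, where $b\in\Ch_{i+1}(C_1u)$ has its vertices in
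$Y_j\cap B(x,R'+C_1u)$ and $|b|_1\le C|z|_1$. The constant $C$ depends only
on $n$ and on a bound for the cardinality of the latter set.
\end{lem}

\begin{proof}
The singular cycle $Az$ lies in $B(x,R+Cu)$ and consists of simplices of
diameter $\le Cu$. It bounds a chain $b_1$ in $B(x,R')$. By barycentric
subdivision, $b_1$ can be chosen in $\Si(Cu)$. Write
$VA-1=\partial h+h\partial$ as in Lemma \ref{carrier}(1). Then
$z=\partial\pi_j(Vb_1-hz)$. So the required linear system is solvable, and
Lemma \ref{linear} gives the bound.
\end{proof}

\subsection{Invariance}

Call a linear map $f:\Ch_i\to\Ch_{i'}$ \emph{uniform} if, for every $t$,
its reach and the norms $|f\sigma|_1$ are bounded on tuples of diameter
$\le t$. Composition with such a map is continuous from $\A^{p,i'}$ to
$\A^{p,i}$. The homotopy of Lemma \ref{carrier}(1) is given by a formula
which does not involve $t$. So, for every uniform chain map $f$ defined up
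to degree $k$, there is a uniform $h$ such that all $k$-cocycles satisfy
\begin{equation}\label{unif}
\kappa\circ f-\kappa=\delta(\kappa\circ h).
\end{equation}
Thus $f$ induces the identity of $\ell^{q,p}H^k(X)$ when $p\le q$.

Let $F:X\to X'$ be a quasi-isometry between manifolds satisfying (V). It
sends balls of a given radius into balls of bounded radius, and it sends
boundedly many points of a net into any ball of given radius. So $F^*$ is
continuous on the spaces $\A^{p,k}$. It commutes with $\delta$ and with
cup-products. The compositions of $F$ with a quasi-inverse define uniform
chain maps. Therefore $F^*$ is a multiplicative topological isomorphism in
packing cohomology. This is the argument of \cite[Section 6]{P}.

\subsection{Packing cohomology equals exact $L^{q,p}$-cohomology}

\begin{pro}\label{iso}
Assume that $X$ satisfies (V), has thick simplices up to degree $k$, and
has uniformly vanishing cohomology up to degree $k-1$. Assume (H) if
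$k\ge3$. Then, for admissible exponents, the Whitney map
$\ell^{q,p}H^k(X)\to EH^{q,p,k}(X)$ is a topological isomorphism.
\end{pro}

\begin{proof}
Take $S=4C_1^n$ in Definition \ref{defthick}, and $j_0$ so large that
$t=r_{j_0}$ satisfies $St\le c$. Write $Y,\pi,W,w,\theta,P$ for the objects
of index $j_0$.

We construct a chain map $\sd$, defined on all tuples of $Y$ of degree
$i\le k$, whose values are chains of $\Ch_i(4C_1^it)$ with vertices in $Y$.
If $\sigma$ has diameter $\le4t$, put $\sd\,\sigma=\sigma$. Otherwise fill
the cycle $\sd\,\partial\sigma$, using uniform vanishing and Lemma
\ref{rips}. By induction on the degree, $\sd\circ\pi$ is uniform. For forms
of degree $\le k$, define
\[
I\omega(\sigma)=\langle\omega,\theta\,\sd\,\pi\sigma\rangle .
\]
Then $Id=\delta I$. By \eqref{block}, $I$ maps $L^s$ continuously to $\A^s$
for $\nu\le s\le\infty$. The map $W$ is continuous from $\A^s$ to $L^s$.

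The exceptional norms cause no difficulty. We have $h^1\subset L^1$ and
$L^\infty\subset bmo$. The map $W$ sends $\A^{1,n}$ to $h^1$, since each of
its terms is a multiple of an atom of radius 1. The map $I$ sends $bmo$ to
$\A^{\infty,0}$, since $bmo$ functions are uniformly locally in $L^\nu$, by
the John--Nirenberg inequality.

A cocycle $\kappa\in\A^{p,k}$ is the coboundary of
$\kappa(o,\cdot)$, for any $o\in X$. So $W\kappa$ is exact. Consequently
$W$ and $I$ induce continuous maps, in opposite directions, between
$\ell^{q,p}H^k(X)$ and $EH^{q,p,k}(X)$.

The map $W$ only involves tuples of $Y$ of diameter $\le4t$, and
$\sd\circ\pi$ fixes these. Hence $WI=P$, which induces the identity by
Proposition \ref{homotopy}. In the other direction, $IW\kappa=\kappa\circ f$
with $f\sigma=\langle w,\theta\,\sd\,\pi\sigma\rangle\in\Ch$. The map $f$
is uniform. It commutes with $\partial$ because $dw=\partial w$, and it
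preserves the augmentation because $\langle1,\theta x\rangle=1$. By
\eqref{unif}, $IW$ induces the identity.
\end{proof}

Theorem \ref{main} follows from Propositions \ref{exist} and \ref{iso}, the
multiplicativity of the Whitney map, and the previous subsection. Note that
$I$ and $W$ are linear and continuous even when $\psi$ does not depend
linearly on $\omega$. This is why limiting exponents need no separate
treatment here.

\begin{rem}\label{sizes}
The proof also describes individual sizes. Let $S_0>0$ and choose
$t\le S_0/4$. Call a cocycle exact if its image under $W$ is. For $S_1$
large enough, restriction identifies $\ell^{q,p}H^k(X)$ with the image of
exact packing cohomology of size $S_1$ in packing cohomology of size $S_0$.
It is injective because $W$ factors through size $S_0$. It is onto because,
for $\kappa$ of size $S_1$, identity \eqref{unif} with
$\kappa\circ f=IW\kappa$ still holds at size $S_0$.

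Passing to this image is necessary, and the words ``at all sizes'' in
\cite{P} should be read accordingly. Indeed, consider a Berger $3$-sphere
with Hopf fibres of length $\varepsilon\ll S_0\ll1$. The signed area of
triangles in the base pulls back to a $2$-cocycle of size $S_0$. It is
nonzero on a lift of a fine triangulation of $S^2$, although
$H^2(S^3)=0$.
\end{rem}

\section{Lower curvature bounds}\label{curv}

In this section $\Ric\ge-(n-1)$ and $\vol B(x,1)\ge v>0$ for all $x$.
Constants depend on $n$ and $v$. Condition (V) holds by the Bishop--Gromov
inequality.

\subsection{Sectional curvature}

\begin{pro}[Grove--Petersen]\label{sec}
If $\sec\ge-1$, then for $r\le c$ every ball $B(x,r)$ is contractible in
$B(x,Cr)$. In particular, $X$ has controlled geometry, with constants
depending only on $n$ and $v$.
\end{pro}

\begin{proof}
This is proved in \cite{GP} for closed manifolds. We recall the argument in
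order to show that it is local. Let $a>0$ be small, and let
$0<d(x,y)<\varepsilon(a)$. Let $\Gamma_x$ be the set of directions at $x$
of minimizing geodesics to $y$, and define $\Gamma_y$ symmetrically.
Suppose that both are $(\frac\pi2+a)$-dense in their unit spheres.

If $a\le d(x,z)\le d(y,z)$, Toponogov's theorem shows that the direction
from $x$ to $z$ is at distance $\ge\frac\pi2-a$ from $\Gamma_x$. So it
lies in the set $\{|\angle(\cdot,\Gamma_x)-\frac\pi2|\le a\}$. This set has
measure $\le C(n)a$, as one sees by approximating $\Gamma_x$ with finite
sets and using polar coordinates in each Voronoi cell. The same holds at
$y$. Thus $\vol B(x,1)\le C(n)a$, which is impossible for a suitable
$a(n,v)$.

Hence, at $x$ or at $y$, some direction makes an angle $<\frac\pi2-a$ with
all minimizing geodesics to the other point. This condition is open and
convex. A partition of unity gives a vector field of norm $\le1$ on
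$\{0<d<\varepsilon\}\subset X\times X$ along which $d$ decreases at rate
$\ge\sin a$. Its trajectories reach the diagonal. They yield paths from $x$
to $y$, of length $\le2d(x,y)/\sin a$, which depend continuously on
$(x,y)$.
\end{proof}

\subsection{Ricci curvature: gluing primitives}

We now use only the Ricci bound. Buser's inequality \cite{Bu} states that
$\|f-f_B\|_{L^2(B)}\le Cr\|df\|_{L^2(B)}$ on balls $B$ of radius $r\le1$,
where $f_B$ is the mean of $f$. We need its analogue for $1$-forms. Fix a
smooth $1$-form $\alpha$ on $X$ and put
\[
E(x,r)=\inf\{\|\alpha-df\|_{L^2(B(x,r))}\ ;\ f\in C^\infty(B(x,r))\}.
\]
This quantity is monotone under inclusion of balls.

\begin{pro}\label{poincare1}
For $r\le c$, we have $E(x,r)\le Cr\|d\alpha\|_{L^2(B(x,Cr))}$.
\end{pro}

The proof occupies this subsection and the next two. Its topological input
is Anderson's argument on short loops, \cite{An}.

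\begin{lem}\label{anderson}
For $\Lambda$ large enough and all $r\le1$, the inclusion
$B(x,r/\Lambda)\subset B(x,r)$ induces zero on real $H_1$.
\end{lem}

\begin{proof}
Let $\rho=r/\Lambda$. Loops at $x$ of length $\le3\rho$ generate
$H_1(B(x,\rho))$. If such a loop $\gamma$ is nonzero in $H_1(B(x,r))$, it
has infinite order in $\pi_1(B(x,r))$. Lift $B(x,r/4)$, minus the cut locus
of $x$, along minimizing geodesics to the universal cover of $B(x,r)$. The
translates of this lift by $\gamma^i$, $0\le i\le\Lambda/12$, are disjoint.
Each has volume $\ge cr^n$. They lie in a relatively compact ball of radius
$r/2$, whose volume is $\le Cr^n$ by Bishop's inequality. This bounds
$\Lambda$ in terms of $n$ and $v$.
\end{proof}

\begin{lem}\label{glue}
There are $C_0,L\ge1$ such that, for $r\le c$,
\[
E(x,r)\le C_0\sup_{z\in B(x,Lr)}E(z,r/2).
\]
\end{lem}

\begin{proof}
Let $L=5\Lambda$, and let $E_*$ be any number larger than the supremum.
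Choose $t=r_j$ with $r/16<4C_1t\le r/8$, and write $Y=Y_j$. For
$y\in Y\cap B(x,Lr)$, pick $f_y$ with
$\|\alpha-df_y\|_{L^2(B(y,r/2))}\le E_*$. When $d(y,y')\le r/8$, let
$\kappa(y,y')$ be the mean of $f_{y'}-f_y$ on $B(y,r/4)$. By Buser's
inequality,
\[
\|f_{y'}-f_y-\kappa(y,y')\|_{L^2(B(y,r/4))}\le CrE_* .
\]
For a triple of diameter $\le r/8$, the three balls involved contain a
common ball of radius $r/8$. So $|\delta\kappa|\le Cr^{1-n/2}E_*$ on such
triples.

Join $\pi_jx$ to each $y\in Y\cap B(x,2r)$ by an edge path $\gamma_y$ in
$Y\cap B(x,3r)$, with at most $C$ edges of length $\le3t$. If
$d(y,y')\le4t$, apply Lemmas \ref{anderson} and \ref{rips} to the cycle
$\gamma_y+(y,y')-\gamma_{y'}$. It bounds a chain of norm $\le C$, made of
triples of diameter $\le r/8$ in $Y\cap B(x,Lr)$. Therefore $\kappa$ is at
most $Cr^{1-n/2}E_*$ in absolute value on this cycle. The functions
$g_y=f_y-\kappa(\gamma_y)$ thus satisfy
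$\|g_{y'}-g_y\|_{L^2(B(y,r/4))}\le CrE_*$.

Put $f=\sum_y\chi^j_yg_y$ on $B(x,r)$. On $B(x,r)\cap B(y,2t)$,
\[
\alpha-df=\sum_{y'}\chi^j_{y'}(\alpha-df_{y'})
-\sum_{y'}(g_{y'}-g_y)\,d\chi^j_{y'},
\]
which has $L^2$ norm $\le CE_*$. Boundedly many such sets cover $B(x,r)$.
\end{proof}

\subsection{Ricci curvature: decay at conical scales}

Let $\mathcal V(z,s)$ be the volume of $B(z,s)$ divided by that of a
hyperbolic ball of radius $s$. It is nonincreasing in $s$ and at most 1.
Call $s$ a \emph{$\zeta$-conical scale at $z$} if $s\le\zeta^2$ and
$\mathcal V(z,\zeta s)-\mathcal V(z,s/\zeta)\le\zeta$. We use the following
part of the Cheeger--Colding almost cone theorem, \cite[Section 4]{ChC}.
See \cite[Section 6]{CJN} for a sharper form, stated on balls.

\begin{thm}[Cheeger--Colding]\label{cone}
Given $R\ge4$ and $\varepsilon>0$, there is $\zeta>0$ with the following
property. Let $s$ be a $\zeta$-conical scale at $z$, and let $g$ be the
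metric obtained by dividing distances by $s$. In this metric there is a
smooth function $u$ on $B(z,R)$ such that
\[
|u-\tfrac12d(z,\cdot)^2|\le1,\qquad|du|\le C(n,v,R),\qquad
\int_{B(z,R)}|\Hess u-g|^2\le\varepsilon .
\]
\end{thm}

\begin{lem}\label{decay}
There is an absolute constant $C_2$ with the following property. For every
$R\ge4$ there is $\zeta>0$ such that, at every $\zeta$-conical scale $s$ at
$z$,
\[
E(z,s)\le C_2e^{-R/4}E(z,Rs)+C_2s\|d\alpha\|_{L^2(B(z,Rs))}.
\]
\end{lem}

\begin{proof}
Rescale so that $s=1$. For $\zeta$ small we then have $\Ric\ge-\frac14$.
Let $u$ be given by Theorem \ref{cone}, for an $\varepsilon$ to be chosen.
Put $B=B(z,R)$, $d\mu=e^{-u}d\mathrm{vol}$ and $d_u^*=e^ud^*e^{-u}$. For a
Lipschitz $1$-form $\gamma$ with compact support in $B$, the weighted
Bochner formula of Lichnerowicz reads
\[
\int(|d\gamma|^2+|d_u^*\gamma|^2)\,d\mu
=\int\big(|\nabla\gamma|^2+(\Ric+\Hess u)(\gamma,\gamma)\big)\,d\mu .
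\]
We claim that, for $\varepsilon$ small enough,
\begin{equation}\label{small}
\Big|\int(\Hess u-g)(\gamma,\gamma)\,d\mu\Big|
\le\frac14\int(|\gamma|^2+|\nabla\gamma|^2)\,d\mu .
\end{equation}
Normalize the integral on the right to be 1, and write $C_R$ for constants
depending on $n,v,R$. The local Sobolev inequality under a lower Ricci
bound, \cite{SC}, applied to $|\gamma|$, gives
$\|\gamma\|_{2n/(n-1)}\le C_R$. Hence
$\int_{\{|\gamma|\ge N\}}|\gamma|^2\le C_RN^{-2/(n-1)}$ for every $N>0$.

Fix a smooth function $\varphi:[0,\infty)\to[0,1]$, equal to 1 on $[0,1]$
and to 0 on $[2,\infty)$. Write $\gamma=\gamma_1+\gamma_2$, with
$\gamma_1=\varphi(|\gamma|/N)\gamma$. Since $|\gamma_1||\gamma|\le4N^2$,
\[
\Big|\int(\Hess u-g)(\gamma_1,\gamma)\,d\mu\Big|
\le C_RN^2\varepsilon^{1/2}.
\]
The form $\gamma_2$ vanishes where $|\gamma|<N$, and
$|\nabla\gamma_2|\le C|\nabla\gamma|$. Integrate by parts once in the
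Hessian term, and use the bounds on $u$ and $du$:
\[
\Big|\int(\Hess u-g)(\gamma_2,\gamma)\,d\mu\Big|
\le C_R\int_{\{|\gamma|\ge N\}}|\gamma|(|\gamma|+|\nabla\gamma|)
\le C_RN^{-1/(n-1)}.
\]
Choosing first $N$ and then $\varepsilon$ proves \eqref{small}. It follows
that
\begin{equation}\label{coercive}
\frac12\int|\gamma|^2d\mu\le\int(|d\gamma|^2+|d_u^*\gamma|^2)\,d\mu .
\end{equation}

Let $\alpha'=\alpha-df$ minimize the $L^2(B,\mu)$ norm among
$f\in W^{1,2}_{loc}(B)$. Then $d_u^*\alpha'=0$, and $f$ is smooth by
elliptic regularity. Since $u\ge-1$, we have
$\int_B|\alpha'|^2d\mu\le e\,E(z,R)^2$. We apply \eqref{coercive} to
$\gamma=\psi\alpha'$, with the Agmon type weight
\[
\psi=\big(e^{(R-1-d(z,\cdot))/4}-1\big)_+ .
\]
We have $|d\psi|\le(\psi+1)/4$, so
\[
|d\gamma|^2+|d_u^*\gamma|^2
\le2\psi^2|d\alpha|^2+2|d\psi|^2|\alpha'|^2
\le2\psi^2|d\alpha|^2+\tfrac14(\psi^2+1)|\alpha'|^2 .
\]
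Consequently
\[
\int\psi^2|\alpha'|^2d\mu\le8\int\psi^2|d\alpha|^2d\mu+e\,E(z,R)^2 .
\]
On $B(z,1)$ we have $\psi\ge e^{R/4}/5$ and $u\le2$. On $B$ we have
$\psi\le e^{R/4}$ and $u\ge-1$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{poincare1}}

Choose $R=2^l\ge4$ so large that $\vartheta=C_2e^{-R/4}$ satisfies
$\vartheta C_0^l\le\frac12$. This is possible because $C_0^l$ is a fixed
power of $R$. Let $\zeta$ be given by Lemma \ref{decay}, and put
$s_i=R^{-i}r/2$.

At any point $z$, at most $N=N(\zeta)$ of the scales $s_i$ fail to be
$\zeta$-conical. Indeed, boundedly many of them exceed $\zeta^2$, the
intervals $[\zeta s_i,s_i/\zeta]$ have bounded overlap, and
$\mathcal V(z,\cdot)$ has total variation $\le1$. This counting argument
comes from \cite{CN}. Use Lemma \ref{decay} at conical scales and
monotonicity of $E$ at the others. For $m\ge N$ we obtain
\[
E(z,s_m)\le\vartheta^{m-N}E(z,r/2)+C_2r\|d\alpha\|_{L^2(B(z,r))}.
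\]
On the other hand, $lm+1$ applications of Lemma \ref{glue} give
\[
E(x,r)\le C_0^{lm+1}\sup_{z\in B(x,2Lr)}E(z,s_m).
\]
Fix $m\ge N$ such that $C_0\vartheta^{-N}2^{-m}\le\frac12$. Then, for all
$x$ and all $r\le c$,
\[
E(x,r)\le\frac12\sup_{z\in B(x,2Lr)}E(z,r/2)
+Cr\|d\alpha\|_{L^2(B(x,3Lr))}.
\]
Iterate this inequality. The radii are halved at each step, so all balls
which occur lie in $B(x,4Lr)$. After $i$ steps the first term is at most
$2^{-i}\|\alpha\|_{L^2(B(x,4Lr))}$, which tends to zero. The other terms
form a geometric series. This proves the proposition.\qed

\subsection{Proof of Theorem \ref{ricci} and Corollary \ref{gap}}

Let $T$ be an $L^2$ current of degree $i\in\{0,1\}$, compactly supported in
$B(x,r)$, with $r\le c$. Assume that $\langle1,T\rangle=0$ if $i=0$, and
that $\partial T=0$ if $i=1$. Buser's inequality and Proposition
\ref{poincare1} show that every smooth $i$-form $\alpha$ satisfies
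\[
|\langle\alpha,T\rangle|\le Cr\|T\|_2\,\|d\alpha\|_{L^2(B(x,Cr))}.
\]
By the Hahn--Banach theorem, $T=\partial T'$, where $T'$ is supported in
the closure of $B(x,Cr)$ and $\|T'\|_2\le Cr\|T\|_2$. So if $T$ is a block,
with $\nu=2$, then $T'$ is a block on $B(x,2Cr)$.

Let $\theta_jx$ be the indicator function of $B(x,r_j)$ divided by its
volume. In degrees 1 and 2, let $\theta_j\sigma$ be such a filling of
$\theta_j\partial\sigma$. In degrees 0 and 1, let $\eta_j\sigma$ be such a
filling of $\theta_{j+1}\sigma-\theta_j\sigma-\eta_j\partial\sigma$. Thus
$X$ has thick simplices up to degree 2, with $\nu=2$, and with constants
depending only on $n,v,S$. Proposition \ref{iso} applies, and Theorem
\ref{ricci} follows as Theorem \ref{main} did.\qed

\medskip
Finally, let $X$ be as in Corollary \ref{gap}. The Bishop--Gromov
inequality bounds the volume of its unit balls from below in terms of
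$n,D,v$. So Corollary \ref{sobolev} holds with $p=q=2$ and $C=C(n,D,v)$. It
holds for $k\le2$ under the Ricci bound, by the above. It holds for all $k$
if $\sec\ge-1$, by Propositions \ref{sec} and \ref{exist}.

Let $\omega$ be an exact eigenform of degree $k$ with eigenvalue
$\lambda$. Write $\omega=d\phi$ with $\|\phi\|_2\le C\|\omega\|_2$. Then
\[
\|\omega\|_2^2=(\phi,d^*\omega)_{L^2}\le C\lambda^{1/2}\|\omega\|_2^2 ,
\]
so $\lambda\ge C^{-2}$. By the Hodge decomposition, every positive
eigenvalue in degree $i$ occurs on exact forms of degree $i$ or $i+1$. Both
statements follow.\qed

\end{document}
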